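\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\E{\mathbf{E}}
\def\X{\mathcal{X}}
\def\Hc{\mathcal{H}}
\def\ov{\overline}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\ra{\rightarrow}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[$p$-adic equidistribution of Hecke translates]{$p$-adic equidistribution of Hecke translates on Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be an $r$-dimensional family of principally polarized abelian varieties of dimension $g\geq2$ over $\ov\Q$, and let $p$ be any prime. We prove that the intersections of $Y$ with the $p^n$-Hecke translates of $r$ divisors of $A_g$ equidistribute on the $p$-adic Berkovich space of $Y$. The limit is the Monge--Amp\`ere measure of a canonical metric on the Hodge bundle, which we construct from degrees of finite flat group schemes and express as an average of Hodge--Tate periods. In contrast with the case of modular curves, the limit need not be the measure defined by the integral model.
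\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This article concerns the distribution, in a family of abelian varieties, of the members which are isogenous to a point of a given divisor of the moduli space $A_g$.

Over $\C$ the answer is known. Hecke points equidistribute (\cite{COU}, \cite{EO}), and intersections with Hecke translates equidistribute towards invariant differential forms (\cite{TT}). For a divisor the form is the curvature of the Petersson metric on the Hodge bundle.

Over $\C_p$ such loci are much sparser. Maulik and Poonen proved that the jumping locus of the Picard number is nowhere dense (\cite{MP}), and the same is conjectured for the Hecke orbit of any proper subvariety (\cite{Fu1}, \cite{Fu2}). The equidistribution problem is therefore posed on the Berkovich space. For the modular curve it was solved by Herrero, Menares and Rivera-Letelier: Hecke orbits converge to the Gauss point (\cite{HMR}, see also \cite{GK}). The first result on intersections is recent.

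\begin{theorem}[Townsend, \cite{To}]
Let $Y\subset X(1)\times X(1)$ be a smooth non-special curve over $\C_p$, having a semistable model with irreducible special fiber. As $v_p(N)\ra\infty$, the points of $Y\cap Y_0(N)$ equidistribute towards the Dirac measure at the canonical point of $Y^{an}$.
\end{theorem}

To our knowledge the problem was open for $A_g$ with $g\geq 2$. We solve it here for the Hecke correspondences at $p$. There is no restriction on the prime, on the dimension of the family, or on its reduction and degenerations.

To state the result, fix $g\geq2$, a prime $p$ and an embedding $\ov\Q\subset\C_p$, with valuation normalized by $v(p)=1$. Let $X$ be the minimal compactification of $A_g$ and $\omega$ the Hodge bundle, a $\Q$-line bundle on $X$. For a principally polarized abelian variety $A$, let $\Hc_n(A)$ be the set of maximal isotropic subgroups $H\simeq(\Z/p^n)^g$ of $A[p^n]$, and let $\delta_n$ be its cardinality.

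We first describe the $p$-adic substitute for the Petersson metric. Let $\alpha:T_pA\ra H^0(A,\Omega^1)$ be the Hodge--Tate map. For a Lagrangian direct summand $L\subset T_pA$ with basis $e_1,\dots,e_g$, put $\alpha(L)=\alpha(e_1)\wedge\dots\wedge\alpha(e_g)$. Define
\[\beta(A)=\int v(\alpha(L))\,dL,\]
where $v$ is taken with respect to the integral structure of $\omega$, and $dL$ is the invariant probability measure. Let $\ov\omega=(\omega,\|\cdot\|)$ be the metrized bundle given by the integral structure, and let $\wh\omega=(\omega,p^{\beta}\|\cdot\|)$. The norm of $s$ in $\wh\omega$ is thus the geometric mean of $|s/\alpha(L)|$.

\begin{theorem}\label{A}
\begin{enumerate}
\item The metric of $\wh\omega$ extends to a continuous semipositive metric on $X^{an}$.
\item There is a constant $b=b(g,p)$ such that $\beta\geq b$ everywhere, with equality whenever the semi-abelian reduction of $A$ has $p$-rank at least $g-1$.
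\item If the polarized reduction of $A$ is a product of supersingular elliptic curves, then $\beta(A)>b$.
\end{enumerate}
\end{theorem}

By a \emph{family} we mean a normal irreducible projective variety $Y$ over $\ov\Q$ of dimension $r\geq1$, together with a principally polarized abelian scheme $(A_x)$ over a smooth dense open subset $Y^0$, whose moduli map extends to a generically finite morphism $\iota:Y\ra X$. The closure of any irreducible subvariety of $A_{g,\ov\Q}$ of positive dimension is the image of a family. Let $F_1,\dots,F_r$ be nonzero Siegel modular forms of level one over $\ov\Q$, of positive weights $k_1,\dots,k_r$. Consider the equations
\begin{equation}\label{system}
F_i(A_x/H_i)=0\quad(1\leq i\leq r),\qquad x\in Y^0,\quad H_1,\dots,H_r\in\Hc_n(A_x).
\end{equation}
Let $I_n$ be the image in $Y$ of the cycle of isolated solutions, counted with multiplicities. If the Hecke translates $T_{p^n}\dv F_i$ meet properly on $Y^0$, this is their intersection cycle.

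\begin{theorem}\label{B}
As $n\ra\infty$, we have weak convergence of measures on $Y_{\C_p}^{an}$:
\[\frac{1}{\delta_n^{\,r}}[I_n]\longrightarrow k_1\cdots k_r\; c_1(\iota^*\wh\omega)^r.\]
\end{theorem}

For example, take $g=4$, $r=1$ and the Schottky form. The theorem then gives the $p$-adic distribution of the members of a pencil of abelian fourfolds which are $p^n$-isogenous to Jacobians.

For curves we get the following. Here $\X$ is the integral minimal compactification.

\begin{corollary}\label{C}
Let $r=1$, and let $\mathcal Y$ be a semistable model of $Y_{\C_p}$ to which $\iota$ extends as a morphism to $\X$.
\begin{enumerate}
\item If all points of the special fiber have $p$-rank at least $g-1$, the limit is $k_1\sum_j\deg(\omega|_{C_j})\,\delta_{\xi_j}$. Here the $C_j$ are the components of the special fiber and the $\xi_j\in Y^{an}$ are the corresponding points.
\item Suppose that $\mathcal Y$ is smooth, that its special fiber is generically ordinary, and that a closed point $\bar y$ corresponds to a product of supersingular elliptic curves. Then some closed disc contained in the residue disc of $\bar y$ carries a proportion of $I_n$ which is bounded below for $n$ large.
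\end{enumerate}
\end{corollary}

So the literal analogue of Townsend's theorem fails in $A_g$. The same function $\beta$ governs the mean Faltings height, which Autissier computed at primes of ordinary reduction (\cite{Au}).

\begin{corollary}\label{D}
Let $A$ be defined over a number field $E$. Then
\[\frac1{\delta_n}\sum_{H\in\Hc_n(A)}h_{Fal}(A/H)=h_{Fal}(A)+\frac{gn}{2}\log p-\frac{\log p}{[E:\Q]}\sum_{\sigma:E\ra\C_p}\beta(A^\sigma)+O(\theta^n),\]
where $\theta<1$ and the implied constant depend only on $g$ and $p$.
\end{corollary}

Two difficulties do not occur for modular curves. The first is that the integral Hecke correspondences at $p$ are not finite, so they do not preserve $\ov\omega$. We follow Fargues's degree (\cite{Fa1}) along the chain of isogenies defined by $L$, and show that the total degree of the chain is $v(\alpha(L))$. For most $L$ the chain quickly reaches a small neighborhood of the ordinary locus. There its dual isogenies lift Frobenius, as in Scholze's anticanonical tower (\cite{Sc}), and this drives it away from any given divisor.

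The second difficulty is that a few branches of the correspondence might lie extremely close to the divisor. The local argument only treats a generic perturbation of (\ref{system}) of size $p^{-n^5}$. We remove the perturbation by a global argument. Almost all solutions are transverse, by a Crofton argument over $\C$ of the kind used in \cite{TT}. Their heights are small on average, so Liouville's inequality makes the transversality quantitative at $p$.

This last step is why we work over $\ov\Q$; we do not treat transcendental families over $\C_p$. Nor do we treat translates of a single cycle of higher codimension, or the nowhere density conjecture.

Section 2 fixes notation. In section 3 we study degrees along a chain of isogenies, and in section 4 we prove theorem \ref{A}. Section 5 shows that Hecke orbits leave every divisor. Sections 6 and 7 contain the complex and the arithmetic arguments. Theorem \ref{B} is proved in section 8, and the corollaries in section 9.

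\section{Siegel modular varieties and Hecke action}

We use the compactifications of \cite{FC}, chapters IV and V. Put $d=g(g+1)/2$. The scheme $\X$ is normal and projective over $\Z$, with geometrically irreducible fibers and with boundary of codimension $g$. Its geometric points are the principally polarized abelian varieties of dimension at most $g$. Write $M_k(R)$ for the modular forms of weight $k$ over $R$. We take $k$ divisible enough that $\omega^k$ is a line bundle on $\X$ generated by forms $G_0,\dots,G_m\in M_k(\Z)$. Replacing the $F_i$ by powers, we assume that they all have weight $k$.

The letter $K$ denotes a complete algebraically closed extension of $\C_p$. A principally polarized abelian variety $A$ over $K$ has a semi-abelian model over $O_K$. The abelian part of its special fiber is the reduction of $A$ in $\X$. The $p$-rank of $A$ means the toric rank plus the $p$-rank of this abelian part. Let $\Omega_A$ be the $O_K$-module of invariant differentials of the model. It defines a valuation $v$ on the fibers of the powers of $\omega$, and we put $u_F(A)=v(F(A))$. Thus $u_F\geq0$ if $F$ is integral, and $\min_ju_{G_j}=0$.

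Let $\Gamma_A$ be the $p$-divisible group of the formal completion of the model along its special fiber. For a finite flat group scheme $C$ over $O_K$ with $\omega_C=\bigoplus O_K/a_i$, one sets $\deg C=\sum v(a_i)$; we use the same word for finitely presented torsion modules. The degree is additive, and $\deg C+\deg C^D=\mathrm{ht}\,C$ (\cite{Fa1}, section 3). For an isogeny $\pi:A\ra A'$ put
\[\deg\pi=v\big(\det(\pi^*:\Omega_{A'}\ra\Omega_A)\big)=\deg\ker(\Gamma_A\ra\Gamma_{A'})\geq0.\]

For $H\in\Hc_n(A)$ let $\pi_H:A\ra A/H$ be the quotient map. The variety $A/H$ is principally polarized, and the dual isogeny $\pi'_H$ satisfies $\pi'_H\pi_H=p^n$. We write $\E_n$ for the average over $\Hc_n(A)$, and
\[\beta_n(A)=\E_n\deg\pi_H.\]
Let $Z_n$ be the coarse moduli space of pairs $(A,H)$ in characteristic zero. Its two projections to $A_g$ extend to finite maps of minimal compactifications, and $\pi_H^*$ extends to an isomorphism between the two pullbacks of $\omega^k$. For $F$ of weight $k$, the product $N_nF=\prod_H\pi_H^*F(A/H)$ is a form of weight $k\delta_n$, and
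\begin{equation}\label{norm}
\delta_n^{-1}u_{N_nF}(A)=\E_nu_F(A/H)+k\beta_n(A).
\end{equation}

Fix a smooth toroidal compactification over $\Z$, and let $\kappa(A)\geq0$ be the valuation at $A$ of a local equation of its boundary. This is a continuous function on $A_g^{an}$ with compact sublevel sets. It vanishes exactly on the locus of good reduction.

\begin{lemma}\label{kappa}
There is a constant $C_0\geq1$ such that $\kappa(A/H)\leq C_0\kappa(A)$ for all $H\in\Hc_1(A)$. If $\deg\pi_H<1$, then $\kappa(A/H)=\kappa(A)/p$.
\end{lemma}
\begin{proof}
Take the closure of the correspondence in the square of the toroidal compactification. The two pullbacks of the boundary to it have the same support, because good reduction is invariant under isogeny. This gives the first assertion.

In the toroidal charts, $\kappa(A)$ is a function of the monodromy form $Q_A$ on the character lattice of the Raynaud torus, homogeneous of degree one. If $\deg\pi_H<1$, then $\pi_H$ kills no $\mu_p$ in this torus, so it is an isomorphism of tori. Under the resulting identification of character lattices we have $Q_A=pQ_{A/H}$, since $\pi'_H$ multiplies the polarization by $p$.
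\end{proof}

We recall some facts on Chambert-Loir measures (\cite{CL}, \cite{CLT}, \cite{Gu}). Let $V$ be a projective variety of dimension $r$ over $\C_p$. A model function on $V^{an}$ is one defined by a vertical $\Q$-Cartier divisor on a model. These functions form a lattice which is dense in the continuous functions. A metric is semipositive if it is a uniform limit of nef model metrics. The measure $c_1(\ov L_1)\cdots c_1(\ov L_r)$ is continuous under uniform limits of semipositive metrics, has total mass $L_1\cdots L_r$, and does not charge proper closed subvarieties.

\begin{lemma}\label{generic}
For $1\leq i\leq r$, let $s_i=\sum_a\lambda_i^aP_{i,a}$ be a polynomial in its own set of variables $\lambda_i$, whose coefficients are sections generating a line bundle $L_i$ on $V$. Give $L_i$ the metric with $\max_a\|P_{i,a}\|=1$. Let $K$ be a completed algebraic closure of $\C_p(\lambda_1,\dots,\lambda_r)$ with the Gauss norm. Then the $s_i$ cut out a zero-cycle on $V_K$ which avoids all proper subvarieties defined over $\C_p$. Its image in $V^{an}$ is $c_1(\ov L_1)\cdots c_1(\ov L_r)$.
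\end{lemma}
\begin{proof}
Let $\phi$ be a model function. Choose a projective model on which $\phi$ is given by a divisor $D$ and the $P_{i,a}$ generate line bundles $\mathcal L_i$. In either fiber, $s_i$ does not vanish identically on any subvariety whose field of definition is algebraic over the one generated by the constants and $\lambda_1,\dots,\lambda_{i-1}$. Hence the $s_i$ meet properly every subvariety of either fiber defined over the constants. It follows that $D\cdot\mathcal L_1\cdots\mathcal L_r$ is the sum of $\phi$ over the zero-cycle. By definition this number is the integral of $\phi$.
\end{proof}

\section{Degrees of isogenies and Hodge--Tate periods}

In this section $g=1$ is allowed. Put $T=T_pA$. The Weil pairing gives a surjection $T\ra T_p(\Gamma_A^D)=\mathrm{Hom}(\Gamma_A,\mu_{p^\infty})$. Pulling back the standard differential of $\mu_{p^\infty}$ defines the Hodge--Tate map $\alpha=\alpha_A:T\ra\Omega_A$. By a theorem of Fargues (\cite{Fa2}; see also \cite{PS}, section 1, which includes $p=2$),
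\begin{equation}\label{coker}
p^2\Omega_A\subset\alpha(T\otimes O_K).
\end{equation}
Put $\ell_A(L)=v(\alpha(L))\in[0,\infty]$. We regard $L$ as a random variable with law $dL$.

\begin{lemma}\label{tail}
There are $C,c>0$, depending only on $g$ and $p$, such that $\ell_A(L)\geq s$ with probability at most $Cp^{-cs}$.
\end{lemma}
\begin{proof}
The space of Lagrangians is covered by finitely many big cells. Each is parametrized by symmetric matrices $S\in\Z_p^d$, and on it $dL$ is proportional to Haar measure. In a basis of $\alpha(T\otimes O_K)$, the period $\alpha(L)$ is a polynomial $P(S)$ over $O_K$ of degree at most $g$.

The reduction of $P$ is nonzero, because every $g$-dimensional subspace $W$ of a symplectic space of dimension $2g$ has a Lagrangian complement. Indeed, write $W=W_0\oplus W_1$ with $W_0$ the radical. The ambient space is then an orthogonal sum $(W_0\oplus W_0')\perp W_1\perp W_1'$, with $W'_0$ isotropic and $\dim W_1'=\dim W_1$. Take $W'_0$ plus the graph of an anti-isometry $W_1\ra W_1'$.

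For a polynomial of bounded degree and Gauss norm one, the set $\{v(P)\geq s\}\subset\Z_p^d$ has measure $O(p^{-cs})$, by Lagrange interpolation in one variable at a time. Finally $\ell_A\leq v(P)+2g$ by (\ref{coker}).
\end{proof}

A Lagrangian $L$ defines subgroups $H_j=L/p^jL$, with $H_j$ uniformly distributed in $\Hc_j(A)$, and a chain of isogenies
\[A=A_0\stackrel{\pi_0}{\longrightarrow}A_1\stackrel{\pi_1}{\longrightarrow}A_2\longrightarrow\cdots,\qquad A_j=A/H_j.\]
The module $L_j=p^{-j}\pi_{H_j}(L)$ is a Lagrangian summand of $T_pA_j$, and the dual isogeny $\pi'_j$ maps $L_{j+1}$ isomorphically onto $L_j$. Put $\ell_j=\ell_{A_j}(L_j)$. Since $\alpha_{A_j}\circ\pi_j'=\pi_j^*\circ\alpha_{A_{j+1}}$, we have
\begin{equation}\label{telescope}
\ell_j=\deg\pi_j+\ell_{j+1}.
\end{equation}

\begin{proposition}\label{descent}
We have $\ell_{j+1}\leq\max(\ell_j/p,\ \ell_j-\frac12)$. In particular, if $\ell_0\leq s$ for an integer $s\geq0$, then $\ell_j\leq2^{2s-j}$ for all $j\geq2s$.
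\end{proposition}
\begin{proof}
Put $\eta=\deg\pi_j$. If $\eta\geq\frac12$ we are done by (\ref{telescope}). Suppose $\eta<\frac12$. It suffices to prove $\ell_{j+1}\leq\eta/(p-1)$.

The kernel $C$ of $\pi'_j:\Gamma_{A_{j+1}}\ra\Gamma_{A_j}$ has degree $g-\eta>g-1$. Hence it has height $g$, $C(K)=\ker\pi'_j$, and $\deg C^D=\eta$. As $L_{j+1}/p$ is a Lagrangian complement of $\ker\pi'_j$, the map $L_{j+1}\ra C^D(K)$ is onto.

We claim that the cokernel $Q$ of the Hodge--Tate map $C^D(K)\otimes O_K\ra\omega_C$ has degree at most $\deg C^D/(p-1)$. Suppose first that $C$ has order $p$. In Oort--Tate coordinates (\cite{OT}), $C$ and $\mu_p$ have equations $x^p=ax$ and $y^p=wy$, with $v(a)=\deg C$ and $v(w)=1$. A nonzero homomorphism is $y=ux$ with $u^{p-1}a=w$, which proves the claim in this case. In general $C$ has a filtration with quotients of order $p$. The degree of the cokernel is subadditive, since $\omega$ is right exact and taking $K$-points is exact. The claim follows.

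Let $Q'=\Omega_{A_{j+1}}/\alpha(L_{j+1}\otimes O_K)$. The map $\pi_j'^*=p(\pi_j^*)^{-1}$ is divisible by an element $\varpi$ of valuation $1-\eta$, so $Q'/\varpi$ is a quotient of $Q$. Its degree is therefore at most $\eta/(p-1)$, which is less than $v(\varpi)$. So $\varpi$ kills $Q'$, and $\ell_{j+1}=\deg Q'\leq\eta/(p-1)$.

For the last assertion, note that $\ell_{j+1}\leq\ell_j-\frac12$ if $\ell_j\geq1$, and $\ell_{j+1}\leq\ell_j/2$ if $\ell_j\leq1$.
\end{proof}

\begin{corollary}\label{uniform}
There are $C>0$ and $\theta<1$, depending only on $g$ and $p$, such that $0\leq\beta(A)-\beta_n(A)\leq C\theta^n$ for all $A$ and $n$.
\end{corollary}
\begin{proof}
By (\ref{telescope}) the difference is $\int\ell_n\,dL$. Where $\ell_0\leq\lfloor n/4\rfloor$ we have $\ell_n\leq2^{-n/2}$. Elsewhere use $\ell_n\leq\ell_0$ and lemma \ref{tail}.
\end{proof}

\section{The canonical metric $\wh\omega$}

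Write $N_n(\sum_j\lambda_jG_j)=\sum_a\lambda^aP_a$. The forms $P_a$ have no common zero on $X$. By (\ref{norm}) and Gauss's lemma,
\begin{equation}\label{model}
\min_au_{P_a}=k\delta_n\beta_n.
\end{equation}
So $\ov\omega_n=(\omega,p^{\beta_n}\|\cdot\|)$ extends to a semipositive model metric on $X^{an}$. By corollary \ref{uniform} these metrics converge uniformly on the dense subset $A_g^{an}$, hence on $X^{an}$. This proves theorem \ref{A} (1).

Suppose that $A$ has good ordinary reduction, and let $M\subset T$ be the Tate module of the multiplicative part of $\Gamma_A$. Then $\alpha$ induces an isomorphism $(T/M)\otimes O_K\simeq\Omega_A$, and
\[\deg\pi_H=\log_p|H\cap (M/p^n)|,\qquad \ell_A(L)=\log_p[T:L+M].\]
So $\beta_n$ and $\beta$ take constant values $b_n$ and $b$ on this locus. Put $\gamma_n=\beta_n-b_n$ and $\gamma=\beta-b$.

\begin{proposition}\label{gamma}
We have $\gamma_n\geq0$, and $\gamma_n(A)>0$ if and only if the reduction of $A$ lies in a certain closed subset $W_n\subset\X_{\F_p}$. Moreover
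\[\gamma(A)=\gamma_n(A)+\E_n\gamma(A/H).\]
In particular $\gamma\geq\gamma_n\geq0$.
\end{proposition}
\begin{proof}
The ordinary locus is dense modulo $p$. So by (\ref{model}) the forms $p^{-k\delta_nb_n}P_a$ are integral. Take for $W_n$ the common zero locus of their reductions. Passing to the limit, we also get $\gamma\geq0$.

Identify $V_p(A/H)$ with $V_pA$, and let $T_H$ be the Tate module of $A/H$. For a Lagrangian subspace $\Lambda\subset V_pA$, functoriality of $\alpha$ gives
\[\deg\pi_H+\ell_{A/H}(\Lambda\cap T_H)=\ell_A(\Lambda\cap T)+\log_p[\Lambda\cap T:p^n(\Lambda\cap T_H)].\]
Integrate over $\Lambda$ for the $Sp(T_H)$-invariant probability measure, and then average over $H$. The average of these measures is $Sp(T)$-invariant, so it is $dL$. Hence $\beta_n(A)+\E_n\beta(A/H)-\beta(A)$ is independent of $A$. On the ordinary locus it equals $b_n$.
\end{proof}

\begin{proof}[Proof of theorem \ref{A} (2)]
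It is enough to show that a point $\bar x\in\X(\ov\F_p)$ of $p$-rank at least $g-1$ is not in $W_n$. Let $B$ be the abelian variety given by $\bar x$. The local-local part of $B[p^\infty]$ has dimension at most one, so $B[p^n]$ has finitely many subgroup schemes. Hence, as $A/\ov\Q_p$ runs over the lifts of $\bar x$, the reductions of the $A/H$ form a finite set. The same holds for a fixed ordinary point $\bar x_0$ of the interior.

Choose an integral linear combination $G$ of the $G_j$ vanishing nowhere on these two finite sets. Scale $N_nG$ to an integral form $G'$ with nonzero reduction. Its divisor has no vertical component and no component in the boundary. If it contained $\bar x$ or $\bar x_0$, then $G'$ would vanish at an abelian variety lifting that point, against the choice of $G$. So $u_{N_nG}$ takes the same value at the lifts of $\bar x$ and of $\bar x_0$. By (\ref{norm}) so does $\beta_n$.
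\end{proof}

\begin{proof}[Proof of theorem \ref{A} (3)]
We first bound $b$. In the ordinary case $\ell_A(L)=\sum_{j\geq1}r_j$, where $r_j$ is the number of elementary divisors of $L\ra T/M$ divisible by $p^j$. Now $r_j$ is at most the number of cyclic subgroups of order $p^j$ in $(L/p^j)\cap(M/p^j)$. The expected value of this number is
\[\frac{|\mathbf P^{g-1}(\Z/p^j)|^2}{|\mathbf P^{2g-1}(\Z/p^j)|}=p^{1-j}\frac{p^g-1}{(p-1)(p^g+1)}.\]
For $g=1$ there is no loss, and $b=p/(p^2-1)$. For $g\geq2$, the inequality $\tanh(gx)<g\tanh x$ gives
\[b\leq\frac{p}{(p-1)^2}\cdot\frac{p^g-1}{p^g+1}<\frac{gp}{p^2-1}.\]

For elliptic curves, $N_n\Delta$ is a constant multiple of $\Delta^{\delta_n}$. So $\beta=p/(p^2-1)$ for every elliptic curve with good reduction. A supersingular curve has a lift whose $p$-divisible group carries an action of $\Z_{p^2}$ (\cite{Gr}). The group $\Z_{p^2}^\times$ is transitive on primitive Tate vectors, so for this lift $v(\alpha(e))=p/(p^2-1)$ for all primitive $e$. A product $A'$ of $g$ such lifts therefore satisfies $\beta(A')\geq gp/(p^2-1)>b$.

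Thus $\gamma_n(A')>0$ for some $n$. By proposition \ref{gamma}, $\gamma(A)\geq\gamma_n(A)>0$ for every $A$ with the same reduction as $A'$.
\end{proof}

\section{Hecke orbits near the ordinary locus}

\begin{lemma}\label{ordinary}
Let $F\in M_k(\Z_p)$ be nonzero modulo $p$. There are $\varepsilon>0$ and an integer $s\geq1$ such that the following hold whenever $H\in\Hc_1(A)$, $\kappa(A)\leq\varepsilon$ and $\deg\pi_H\leq\varepsilon$.
\begin{enumerate}
\item If $u_F(A)<\frac12$, then $u_F(A/H)=u_F(A)/p$.
\item Some $H'\in\Hc_s(A)$ containing $H$ satisfies $u_F(A/H')<\frac12$.
\end{enumerate}
\end{lemma}
\begin{proof}
The two inequalities define a compact subset $U_\varepsilon\subset Z_1^{an}$. Any open condition which holds on $U_0$ therefore holds on some $U_\varepsilon$. On $U_0$ the variety $A$ has good ordinary reduction, $H$ is \'etale, and $\pi'_H$ reduces modulo $p$ to Frobenius.

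(1) Let $P(A)=[F(A):G_0(A):\dots:G_m(A)]$. On $U_0$, the point $P(A)$ is congruent modulo $p$ to the coordinatewise $p$-th power of $P(A/H)$. Having projective distance less than $|p|^{1/2}$ is an open condition, and it implies
\[\min(\tfrac12,u_F(A))=\min(\tfrac12,p\,u_F(A/H)).\]

(2) This condition is open, since $Z_s^{an}\ra Z_1^{an}$ is an open map. So take $(A,H)\in U_0$, and choose any $H''\in\Hc_s(A)$ containing $H$. It is \'etale. By Serre--Tate theory (\cite{Ka}), the polarized deformations of the reduction of $A/H''$ form a formal torus of dimension $d$. Division by the multiplicative part of the $p^j$-torsion raises the coordinates to the power $p^j$.

Let $q$ be the coordinate of $A/H''$. For $\zeta\in\mu_{p^{s-1}}^d$ let $B_\zeta$ have coordinate $\zeta q$. The quotient of $B_\zeta$ by its multiplicative $p^{s-1}$-torsion is $A/H$. Dualizing $B_\zeta\ra A/H\ra A$, we see that $B_\zeta=A/H'$ for some $H'\in\Hc_s(A)$ containing $H$.

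Let $e$ bound the multiplicities of $F$ modulo $p$ on the moduli stack. In the coordinates $q(1+z)$, the form $F$ is a series $f\in O_K[[z_1,\dots,z_d]]$ in which some monomial $z^a$ with $|a|\leq e$ has a unit coefficient. Let $\zeta_0$ be a primitive $p^{s-1}$-th root of unity. Form the divided difference of $f$ of multi-order $a$, with nodes $\zeta_0^i-1$ $(0\leq i\leq e)$ in each variable. It is congruent to the coefficient of $z^a$ modulo the maximal ideal, so it is a unit. It is also a sum of values $f(\zeta-1)$, each divided by a product of at most $e$ differences of nodes. For $s$ large these differences have valuation at most $e/\varphi(p^{s-1})$. Hence $u_F(B_\zeta)\leq e^2/\varphi(p^{s-1})$ for some $\zeta$, and this is less than $\frac12$ once $s$ is large in terms of $e$.
\end{proof}

\begin{proposition}\label{escape}
Let $F\in M_k(\ov\Z_p)$ have nonzero reduction, and let $c>0$. There are $C>0$ and $\theta<1$ such that
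\[\E_n\min(1,u_F(A/H))\leq C\theta^n\]
for all $n$, all $K$, and all $A$ over $K$ with $\kappa(A)\leq c$.
\end{proposition}
\begin{proof}
Replacing $F$ by the product of its Galois conjugates increases $u_F$. So we may assume that $F$ is defined over $\Z_p$. Take $\varepsilon$ and $s$ from lemma \ref{ordinary}, and consider the random chain $(A_j)$ of section 3. Call $j$ \emph{admissible} if $(A_j,\ker\pi_j)\in U_\varepsilon$. This depends only on $H_{j+1}$.

Fix a small $\eta>0$ and put $s_0=\lfloor\eta n\rfloor$. By lemma \ref{tail}, $\ell_0\leq s_0$ outside an event of exponentially small probability. In that case proposition \ref{descent} and lemma \ref{kappa} give, for $j>2s_0$,
\[\deg\pi_j\leq2^{2s_0-j},\qquad \kappa(A_j)\leq c\,C_0^{2s_0+1}p^{2s_0+1-j}.\]
If $\eta$ is small and $n$ is large, all $j\geq n/3$ are then admissible.

Conditionally on $H_{j+1}$, the group $H_{j+s}/H_j$ is uniformly distributed among the $p^{d(s-1)}$ elements of $\Hc_s(A_j)$ containing $\ker\pi_j$. Indeed, write $T=L\oplus M$ with $M$ Lagrangian. The Lagrangians congruent to $L$ modulo $p^{j+1}$ are the graphs of $p^{j+1}S$ with $S$ symmetric. In $T_pA_j=p^{-j}L\oplus M$ they become the graphs of $pS$.

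By lemma \ref{ordinary} (2), the event that $j$ is admissible and $u_F(A_{j+s})\geq\frac12$ thus has conditional probability at most $1-p^{-ds}$. Apply this to the multiples $j$ of $s$ in $[n/3,\,2n/3-s]$. Outside another event of exponentially small probability, we get $u_F(A_j)<\frac12$ for some $j\in[n/3,2n/3]$. Then $u_F(A_n)\leq p^{-n/3}$ by lemma \ref{ordinary} (1).
\end{proof}

\section{Regular solutions over the complex numbers}

We return to the family $Y$. Let $\wt Y^0_n\ra Y^0$ be the finite \'etale cover of degree $\delta_n^r$ parametrizing the tuples $(x,H_1,\dots,H_r)$, and let $\wt Y_n$ be the normalization of $Y$ in it. The equations (\ref{system}) are given by sections
\[s_i=\pi_{H_i}^*F_i(A_x/H_i)\]
of the pullback of $\omega^k$ to $\wt Y_n$. Put $\mathfrak d=k^r(\iota^*\omega)^r$.

Define effective cycles as follows. Let $V_0=\wt Y_n$, and let $V_i$ be the divisor of $s_i$ on those components of $V_{i-1}$ where $s_i\neq0$. Since $\omega$ is nef,
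\begin{equation}\label{bezout}
\deg_{\omega^k}V_i\leq \mathfrak d\,\delta_n^r.
\end{equation}
Each isolated solution occurs in $V_r$ with its multiplicity. So $\deg I_n\leq\mathfrak d\,\delta_n^r$.

\begin{definition}
A solution of (\ref{system}) is regular if each $A_x/H_i$ is a smooth point of the reduced divisor of $F_i$ in the moduli stack, and local equations of these reduced divisors pull back to local coordinates on $\wt Y_n^0$.
\end{definition}

A regular solution is isolated. Its multiplicity is $e_1\cdots e_r$, where $e_i$ is the order of $F_i$ at $A_x/H_i$. The $e_i$ are bounded independently of $n$.

Let $\Gamma=Sp_{2g}(\Z)$, $G=Sp_{2g}(\R)$, and let $\|F\|_\infty=|F(\tau)|\det(\mathrm{Im}\,\tau)^{k/2}$ be the Petersson norm. The next lemma uses $g\geq2$.

\begin{lemma}\label{integrable}
If $F\neq0$, then $\log\|F\|_\infty$ is integrable on $\Gamma\backslash G$.
\end{lemma}
\begin{proof}
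Write $\tau=x+iy$. We integrate over the set where $x\in[0,1]^d$ and $y$ is Minkowski reduced, with diagonal entries $\sqrt3/2\leq y_1\leq\dots\leq y_g$. There $F$ is bounded. The mean of $\log|F(x+iy)|$ over $x$ is a finite convex function of $y$, so it is at least $-C(1+y_g)$. The invariant measure is $\det(y)^{-g-1}dx\,dy$, and $\det y\asymp\prod y_i$. After integrating the off-diagonal entries, we are left with $\int y_g\prod_iy_i^{-i-1}dy_i$. This converges for $g\geq2$.
\end{proof}

\begin{proposition}\label{count}
The total multiplicity of the regular solutions is $(\mathfrak d+o(1))\delta_n^r$.
\end{proposition}
\begin{proof}
Only the lower bound is needed, and we may count over $\C$. Let $\Theta$ be the Chern form of the Petersson metric on $\omega$, and give $\Gamma\backslash G$ its invariant probability measure. By lemma \ref{integrable}, the integral $\int\log\|F\|_\infty(h\tau)\,dh$ is finite, and it is independent of $\tau$. So for any complex manifold $S$ with a holomorphic map to the Siegel space, the Poincar\'e--Lelong formula gives an equality of positive currents
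\begin{equation}\label{crofton}
\int_{\Gamma\backslash G}[\dv(F\circ h)|_S]\,dh=k\,\Theta|_S.
\end{equation}

Let $U\subset Y^0(\C)$ be a simply connected open set with period map $\tau$. Let $n_U(h_1,\dots,h_r)$ be the total multiplicity of the regular solutions of $F_i(h_i\tau(x))=0$ in $U$. This is a lower semicontinuous function on $(\Gamma\backslash G)^r$. By transitivity of $G$ and Sard's theorem, for almost all $(h_i)$ the successive intersections are generically transverse and all solutions are regular. Applying (\ref{crofton}) $r$ times gives $\int n_U=k^r\int_U\Theta^r$.

The sheets of $\wt Y_n^0$ over $U$ correspond to $r$-tuples of points of
\[\Gamma\backslash\Gamma\,\mathrm{diag}(p^{n/2}I_g,p^{-n/2}I_g)\,\Gamma.\]
These finite sets equidistribute in $\Gamma\backslash G$ (\cite{COU}, \cite{EO}). So the regular solutions over $U$ have total multiplicity at least $(k^r\int_U\Theta^r-o(1))\delta_n^r$. Now exhaust $Y^0(\C)$, up to a null set, by disjoint such $U$. We conclude because $\int_{Y^0(\C)}\Theta^r=(\iota^*\omega)^r$: the Chern forms of Hodge metrics compute the Chern classes of the canonical extensions (\cite{Ko}, section 5).
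\end{proof}

\section{Heights of solutions}

By proposition \ref{count} and (\ref{bezout}), shrinking $Y^0$ changes $I_n$ by a cycle of degree $o(\delta_n^r)$. We may also replace $Y$ by a finite cover which is \'etale over $Y^0$, since both sides of theorem \ref{B} push forward to the same multiple. Let $X'$ be the fine moduli space with full level $3$ or $4$, prime to $p$. We assume from now on that:
\begin{itemize}
\item $Y^0$ is affine, has \'etale coordinates $t=(t_1,\dots,t_r)$, and lies in a standard affine chart of a fixed projective embedding of $Y$;
\item $Y^0$ maps quasi-finitely to $X'$, and $G_0$ has no zero on it;
\item each $F_i$ is integral with nonzero reduction at our place;
\item all the data are defined over a number field $E$.
\end{itemize}
The letter $C$ denotes constants depending on these data but not on $n\geq1$. Let $h(A)$ be the Weil height of $[G_0(A):\dots:G_m(A)]$.

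\begin{lemma}\label{heights}
We have $h(A/H)\leq h(A)+Cn$ for $H\in\Hc_n(A)$. The sum of $h(A_x)$ over the isolated solutions is at most $Cn\delta_n^r$.
\end{lemma}
\begin{proof}
Consider the ratio $\max_j|\pi_H^*G_j(A/H)|/\max_j|G_j(A)|$. At a finite place it is at most $1$. At an infinite place and for $n=1$ it is bounded, because it extends continuously to the minimal compactification of $Z_1$. For general $n$ it is therefore at most $C^n$. This proves the first assertion.

Give $\omega^k$ the metric with $\max_j\|G_j\|=1$ at every place. Effective cycles then have non-negative height. The bounds just proved give $\sum_w\log\sup\|s_i\|_w\leq Cn$, the places having their usual weights. By the inductive formula for heights (\cite{CLT}),
\[h(V_i)\leq h(V_{i-1})+Cn\deg_{\omega^k}V_{i-1}.\]
Since $h(V_0)=\delta_n^rh(Y)$, the inequality (\ref{bezout}) gives $h(V_r)\leq Cn\delta_n^r$.
\end{proof}

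On $\wt Y_n^0$ we have the regular functions
\[f_i=s_i/G_0(A_x),\qquad g_{ij}=\pi_{H_i}^*G_j(A_x/H_i)/G_0(A_x).\]
At a regular solution $\tilde x$, center the coordinates $t$ and write
\[f_i=l_i(t)^{e_i}+\text{terms of higher order}.\]
The $l_i$ are independent linear forms, determined up to roots of unity.

\begin{proposition}\label{liouville}
All but $O(\delta_n^r/n)$ of the regular solutions $\tilde x$ have the following properties over $\C_p$.
\begin{enumerate}
\item The map $t$ has an analytic section through $\tilde x$ over the polydisc $v(t)>Cn^3$. On it the $f_i$, the $g_{ij}$ and the affine coordinates of $Y$ have valuation at least $-Cn^3$.
\item $v(\det(l_1,\dots,l_r))\leq n^3$.
\end{enumerate}
\end{proposition}
\begin{proof}
Cover $X'$ by finitely many affine charts, each having \'etale coordinates and a nowhere vanishing $G_j$. We may assume that $Y^0$ maps to the first chart. Let $Z'$ be the Hecke correspondence $Z_1$ with level structure. Both of its projections to $X'$ are finite \'etale. Cover $Z'$ by the preimages of pairs of charts, with coordinates pulled back by the first projection. Fix closed embeddings of all these charts and of $Y^0$ into affine spaces, and put $\sigma(z)=1+\log_p^+\|z\|$ for a $\C_p$-point $z$ of one of them.

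Let $f$ be a fixed regular function on a chart. The coordinate derivations are polynomial vector fields, and $v(a!)\leq|a|$. Hence
\begin{equation}\label{taylor}
v(\partial^af(z)/a!)\geq-C|a|\,\sigma(z)\qquad(a\neq0).
\end{equation}

A solution $\tilde x$ gives $r$ chains of $n$ isogenies, hence $rn$ points $z$ of $Z'$. Assign to each abelian variety in these chains the first chart containing it. This rule is Galois equivariant. Let $\Sigma(\tilde x)$ be the sum of $\sigma(x)$ and of the $\sigma(z)$. By (\ref{taylor}), for every $\rho\geq0$ the branch of the correspondence through $z$ is defined on the polydisc $v>\rho+C\sigma(z)$, and maps it into the polydisc $v>\rho$. Composing, we get a section through $\tilde x$ over $v(t)>C\Sigma(\tilde x)$. On it $|f_i|$ and $|g_{ij}|$ are at most $\max_j|G_j/G_0|$, evaluated on $Y^0$. This quantity and the affine coordinates of $Y$ are at most $p^{C\Sigma(\tilde x)}$. So (1) holds if $\Sigma(\tilde x)\leq n^3$.

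All charts are quasi-finite over $X$. By lemma \ref{heights}, the affine coordinates of $x$ and of the points $z$ thus have height at most $C(h(A_x)+n)$. So do the values at these points of any fixed regular functions.

Let $G_j$ be the form attached to the chart of $A_x/H_i$. Then $l_i^{e_i}$ is $g_{ij}(\tilde x)$ times the leading Taylor form of $F_i/G_j$ at $A_x/H_i$, composed with the differential of $t\mapsto A_t/H_i$. Both $g_{ij}(\tilde x)$ and this differential are products of $n+1$ factors, whose entries are values of fixed regular functions. Hence $J=\det(l_1,\dots,l_r)$ satisfies
\[h(J)\leq Cn(h(A_x)+n).\]

The set of regular solutions is stable under $\mathrm{Gal}(\ov\Q/E)$, and a fixed power of $J$ is Galois equivariant. The sum over this set of the local heights at our place is therefore at most a constant times the sum of the global heights. Using $h(J^{-1})=h(J)$ and lemma \ref{heights}, we get
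\[\sum_{\tilde x}\big(\Sigma(\tilde x)+|v(J)|\big)\leq C\sum_{\tilde x}n(h(A_x)+n)\leq Cn^2\delta_n^r.\]
So the summand exceeds $n^3$ for only $O(\delta_n^r/n)$ solutions.
\end{proof}

We call a regular solution \emph{good} if it has the properties (1) and (2).

\section{Equidistribution of the intersections}

Put $R=n^5$. Take independent variables $\lambda_{ij}$, and let $K$ be as in lemma \ref{generic}. Consider the perturbed forms
\[F_i'=F_i+p^R\sum_j\lambda_{ij}G_j.\]
By lemma \ref{generic}, the forms $N_nF'_i$ cut out a zero-cycle on $Y_K$, supported in $Y^0_K$. It is the image of the cycle on $\wt Y^0_{n,K}$ defined by
\begin{equation}\label{perturbed}
f_i+p^R\sum_j\lambda_{ij}g_{ij}=0\qquad(1\leq i\leq r).
\end{equation}
Let $\nu_n$ be its image in $Y^{an}$, divided by $\delta_n^r$. It has mass $\mathfrak d$.

\begin{proposition}\label{limit}
The measures $\nu_n$ converge weakly to $k^rc_1(\iota^*\wh\omega)^r$.
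\end{proposition}
\begin{proof}
By lemma \ref{generic}, (\ref{norm}) and Gauss's lemma, $\nu_n=c_1(\ov L_{n,1})\cdots c_1(\ov L_{n,r})$. Here $\ov L_{n,i}$ is the semipositive model metric obtained by multiplying the metric of $\iota^*\ov\omega_n^{\,k}$ by $p^{\psi_{n,i}}$, where
\[\psi_{n,i}(A)=\E_n\min(R,u_{F_i}(A/H)).\]
By proposition \ref{escape}, $0\leq\psi_{n,i}\leq Cn^5\theta^n$ on any given compact subset of $A_g^{an}$.

Let $\phi\geq0$ be a model function on $Y^{an}$ whose support does not meet the preimage of the boundary. Replace the $\ov L_{n,i}$ by $\iota^*\ov\omega_n^{\,k}$ one at a time. By the symmetry of intersection numbers, each step changes the integral of $\phi$ by the integral of $\psi_{n,i}$ against $dd^c\phi$ times $r-1$ semipositive Chern forms. This signed measure is carried by the support of $\phi$. Its total variation is bounded independently of $n$, since $dd^c\phi$ is a difference of two fixed semipositive forms. Therefore
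\[\int\phi\,d\nu_n-k^r\int\phi\,c_1(\iota^*\ov\omega_n)^r\longrightarrow0.\]
As $\ov\omega_n\ra\wh\omega$ uniformly, the proposition holds for these test functions. It holds in general because all the measures have mass $\mathfrak d$, and the limit does not charge the preimage of the boundary.
\end{proof}

\begin{proof}[Proof of theorem \ref{B}]
Let $n$ be large, let $\tilde x$ be a good solution, and put $\rho=n^4$. We use the coordinates $w_i=l_i(t)$. By Cauchy's inequalities and proposition \ref{liouville}, the matrix of the $l_i$ and its inverse have entries of valuation at least $-Cn^3$. Hence $v(t)\geq\rho-Cn^3$ on the open polydisc $v(w)>\rho-1$, and the section through $\tilde x$ identifies this polydisc with an open subset of $\wt Y_n^{an}$. On it,
\[v(f_i-w_i^{e_i})\geq(e_i+1)\rho-Cn^3>e_i\rho,\qquad v(p^Rg_{ij})\geq n^5-Cn^3>e_i\rho.\]

Let $B(\tilde x)$ be the closed polydisc $v(w)\geq\rho$. After division by $p^{e_i\rho}$, the equations (\ref{perturbed}) reduce on $B(\tilde x)$ to $(w_i/p^\rho)^{e_i}=0$. So they have exactly $e_1\cdots e_r$ solutions in $B(\tilde x)$, counted with multiplicity. The same holds for the unperturbed equations, whose only solution in $B(\tilde x)$ is therefore $\tilde x$.

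The polydiscs $B(\tilde x)$ are pairwise disjoint. To see this, let $B'(\tilde x)$ be the image of the polydisc $v(t)\geq\rho/2$ under the section through $\tilde x$. It contains $B(\tilde x)$. It contains no solution other than $\tilde x$: at any other point, choose $i$ with $v(w_i)$ minimal, and then $v(f_i-w_i^{e_i})>e_iv(w_i)$. If $B'(\tilde x)$ meets $B'(\tilde y)$, the two polydiscs in the $t$-space coincide, since they have the same radius. The two sections then coincide too, since $t$ is \'etale and separated. So $\tilde x=\tilde y$.

Let $\phi$ be a model function on $Y^{an}$. Its value at a point depends only on the projective coordinates modulo a fixed power of $p$. On $B(\tilde x)$ these are congruent to those of $x$ modulo $p^{\rho-Cn^3}$. So for $n$ large, $\phi$ is constant on the image of each $B(\tilde x)$.

Let $\mathfrak d_n\delta_n^r$ be the total multiplicity of the good solutions. By propositions \ref{count} and \ref{liouville}, $\mathfrak d_n\ra\mathfrak d$. The positive measures $\delta_n^{-r}[I_n]$ and $\nu_n$ have mass at most $\mathfrak d$. We have found in each a part of mass $\mathfrak d_n$, and these two parts give $\phi$ the same integral. Thus
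\[\Big|\delta_n^{-r}\int\phi\,d[I_n]-\int\phi\,d\nu_n\Big|\leq2(\mathfrak d-\mathfrak d_n)\sup|\phi|\longrightarrow0.\]
The theorem follows from proposition \ref{limit}.
\end{proof}

\section{Applications: curves and Faltings heights}

\begin{proof}[Proof of corollary \ref{C}]
In case (1), $\beta$ is constant on $Y^{an}$ by theorem \ref{A}. So $c_1(\iota^*\wh\omega)=c_1(\iota^*\ov\omega)$, which gives the stated sum of Dirac measures.

In case (2), let $U$ be the residue disc of $\bar y$ and $\xi$ its boundary point. By theorem \ref{A}, the continuous function $\gamma$ is positive on $U$ and vanishes at $\xi$. So it is not constant on $U$. A harmonic function on an open disc is constant, so $dd^c\gamma\neq0$ on $U$. Since $c_1(\iota^*\ov\omega)$ is supported at $\xi$, the positive measure $c_1(\iota^*\wh\omega)$ charges $U$. It then charges an open disc of smaller radius, and theorem \ref{B} gives the assertion.
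\end{proof}

\begin{proof}[Proof of corollary \ref{D}]
Enlarge $E$ so that $A$ is semistable and $A[p^n]$ is rational. This changes none of the terms. Faltings's isogeny formula (\cite{Fal}) reads
\[h_{Fal}(A/H)=h_{Fal}(A)+\frac12\log|H|-\frac{\log p}{[E:\Q]}\sum_{\sigma:E\ra\C_p}\deg\pi_H^\sigma.\]
Average over $H$ and apply corollary \ref{uniform}.
\end{proof}

\end{document}
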